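\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\CC}{\mathscr C}
\newcommand{\LE}{\operatorname{LE}}
\newcommand{\BE}{\operatorname{BE}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Loop-erased walk among random conductances]{Loop-erased random walk in random conductance models in four and higher dimensions}
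\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quenched invariance principle for the loop-erased random walk among random conductances on $\Z^d$, $d\ge4$, parametrized by its own length. The conductances are either i.i.d.\ with an arbitrary supercritical law on $[0,\infty)$, or uniformly elliptic and merely stationary and ergodic. In the critical dimension $d=4$ the normalization is exactly
$$
n^{1/2}(\log n)^{1/6},
$$
and we also find sharp quenched asymptotics of the escape probabilities. Thus Lawler's logarithmic correction survives both the traps that make the heat kernel anomalous and arbitrarily slow decay of correlations. The proof derives a renormalization flow from Green's function bounds alone. In the ergodic case the flow is solved with no rate of homogenization, using square-summability of the changes of the effective coefficients across scales.
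\end{abstract}
\maketitle

\section{Introduction and Results}

Random walks among random conductances are known to homogenize in great generality. Much less is known about functionals of the path that depend on its microscopic self-intersections, such as the loop-erasure.

To fix the setting, attach conductances $\omega_{xy}=\omega_{yx}\in[0,\infty)$ to the nearest-neighbor edges of $\Z^d$ and put $\pi(x):=\sum_y\omega_{xy}$. Let $Y=(Y_t)$ be the walk that jumps from $x$ to $y$ at rate $\omega_{xy}$. Its jump chain $X$ has transition probabilities $\omega_{xy}/\pi(x)$. We write $P^x$ for their law in a fixed environment. The law $\PP$ of $\omega$ will satisfy one of two assumptions:
\begin{enumerate}
\item[(I)] The conductances are i.i.d.\ and $\PP(\omega_b>0)>p_{\rm c}(d)$, the bond percolation threshold.
\item[(E)] The conductances are stationary and ergodic under shifts, and take values in a compact subset of $(0,\infty)$.
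\end{enumerate}
Let $\CC$ be the infinite cluster of positive conductances and let $\PP_0:=\PP(\,\cdot\,|\,0\in\CC)$. In both cases $Y$ scales, for $\PP_0$-a.e.\ $\omega$, to a Brownian motion with a deterministic non-degenerate covariance $\Sigma$ (Sidoravicius and Sznitman~\cite{SS}, Andres, Deuschel and Slowik~\cite{ADS}, Andres, Barlow, Deuschel and Hambly~\cite{ABDH}).

Finer properties need not be universal. Under (I), traps can slow down the decay of the return probability in $d\ge5$ (Berger, Biskup, Hoffman and Kozma~\cite{BBHK}) and, by a logarithmic factor, in $d=4$ (Biskup and Boukhadra~\cite{BB}). Biskup and Boukhadra asked whether this anomaly affects the loop-erasure, and what the scaling limit of the loop-erasure is for general conductance laws and dimensions \cite[Remarks~1.3(6)]{BB}.

For constant conductances, Lawler proved that the limit is Brownian motion in $d\ge5$~\cite{L80} and $d=4$~\cite{L86}. In $d=4$ only a fraction of order $(\log n)^{-1/3}$ of the steps survives~\cite{L95}, and sharp asymptotics were obtained by Lawler, Sun and Wu~\cite{LSW}. These results underlie the recent scaling limit of the uniform spanning tree of $\Z^4$ (Liu~\cite{Liu}). In random media, Yadin and Yehudayoff~\cite{YY} identified the limit on planar percolation clusters. Cai, Croydon, Li and Shiraishi~\cite{CCLS} recently did so for a class of three-dimensional networks that includes percolation clusters. Both works treat curves up to reparametrization. In $d\ge4$ Brownian motion is a simple curve, so the parametrization is the whole problem. In $d=4$ it is determined by intersections at all scales.

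We answer the question for all $d\ge4$. Let $\eta=(\eta_n)_{n\ge0}:=\LE(X)$ be the chronological loop-erasure of $X$, and let $\sigma_n$ be the time of the last arrival of $Y$ at $\eta_n$.

\begin{theorem}\label{T1}
Let $d\ge4$ and assume {\rm(I)} or {\rm(E)}. Set $a_n:=n(\log n)^{1/3}$ if $d=4$ and $a_n:=n$ if $d\ge5$. There is a deterministic $\kappa\in(0,\infty)$ such that, for $\PP_0$-a.e.\ $\omega$, we have $\sigma_n/a_n\to\kappa$ in $P^0$-probability, and
\begin{equation}
t\mapsto a_n^{-1/2}\,\eta_{\lfloor nt\rfloor}
\end{equation}
converges in law under $P^0$ to Brownian motion with covariance $\kappa\Sigma$.
\end{theorem}

Our second result gives the asymptotics of the intersection probabilities. Let $B(x,r)$ be the closed Euclidean ball and $A(x;r,r'):=B(x,r')\setminus B(x,r)$. We identify paths with their ranges when taking intersections. For a path $S$, let $S^\circ$ be the set of sites it visits after the last visit to its starting point. For independent copies $S_1,S_2,S_3$ of $X$ started at $x\in\CC$, and $j\in\{2,3\}$, put
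\begin{align}
p_j(x,r)&:=P\bigl(S_i^\circ\cap\LE(S_l)\cap B(x,r)=\emptyset\text{ for all }1\le l<i\le j\bigr),\label{pj}\\
q(x;r,r')&:=P\bigl(S_2\cap\LE(S_1)\cap A(x;r,r')\ne\emptyset\bigr).
\end{align}

\begin{theorem}\label{T2}
Let $d=4$ and assume {\rm(I)} or {\rm(E)}. The limits
\begin{equation}
\lim_{r\to\infty}(\log r)^{1/3}p_2(0,r)\qquad\text{and}\qquad\lim_{r\to\infty}(\log r)\,p_3(0,r)
\end{equation}
exist and are finite $\PP_0$-a.s., and both are positive with positive probability. Moreover, $\PP_0$-a.s.,
\begin{equation}\label{universal}
\lim_{r\to\infty}q(0;r,r^\theta)=1-\theta^{-1/3},\qquad\theta>1.
\end{equation}
\end{theorem}

One cannot ask for almost-sure positivity in general, since $p_2(0,r)=0$ when the origin lies in a dead end of $\CC$ and $r$ is large.

The mechanism is as follows. At each scale, each pair of paths in \eqref{pj} collides with a small probability $q$. So $p_2$ loses a fraction $q$ and $p_3$ a fraction $3q$. Three mutually avoiding paths emanate from the first collision point, so $q$ is itself a spatial average of $p_3$. In a homogeneous medium this gives the equation $q'=-3q^2$ in the variable $\log r$, and hence the exponent $1/3$.

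In a random medium the flow depends on the location. A relative error $o(1)$ in $q$ gives at best $(\log r)^{-1/3+o(1)}$, which is too weak for an invariance principle. Under (E), moreover, homogenization can be arbitrarily slow. We therefore compare the medium at each scale with its \emph{local} effective coefficients at that scale. These are smooth functions of a reverse martingale, and we show that they enter an upper bound on $q$ only through its quadratic variation, which is finite.

\begin{remarks}
(1) Assumption (I) involves no moment condition. It covers all supercritical percolation clusters and the anomalous environments of \cite{BBHK,BB}. It also covers laws with infinite mean, for which $X$ itself is not diffusive. If $\E\omega_b<\infty$, the ergodic theorem shows that $X$ needs asymptotically $\kappa\,\E_0[\pi(0)]\,a_n$ steps to produce $n$ steps of $\eta$.

(2) For constant conductances, the flow just described, the decomposition at the first collision and the grouping of scales into growing blocks come from \cite{L95,LSW}. Those proofs use translation invariance and estimates on cut times. We replace these by potential theory and Lawler's reversal bijection. Green's function hypotheses above a polylogarithmic scale are also the starting point of \cite{CCLS}. Summing increments of a monotone quantity over scales is familiar from quantitative homogenization~\cite{AKM}. The case $d\ge5$ is a short adaptation of \cite{L80}.

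(3) We do not treat environments that are both correlated and degenerate.
\end{remarks}

Section~\ref{s2} reduces the theorems to a Key Lemma, which contains the flow, and two propositions. The Key Lemma is proved in Section~\ref{s3} and a second-moment bound in Section~\ref{s4}. The flow is solved in Sections~\ref{s5} and~\ref{s6}. The Green's function estimates used along the way are proved in Sections~\ref{s7} and~\ref{s8}.

\section{Key steps of the proof}\label{s2}

Let $G(x,y)$ be the expected number of visits of $X$ to $y$ under $P^x$, and let $g(x,y):=G(x,y)/\pi(y)$. This is the Green's function of $Y$, and it is symmetric. A finite set $F\subset\CC$ has equilibrium measure $e_F(y):=\pi(y)P^y(X\text{ never returns to }F)$, $y\in F$, whose mass is the capacity $\cp F$. The potential $ge_F(x)$ is the probability of hitting $F$ from $x$. In particular, $\cp(y)=1/g(y,y)$ and
$$
H(x,y):=P^x(X\text{ hits }y)=g(x,y)\cp(y).
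$$
Sets of sites are intersected with $\CC$ where appropriate. We use the following known facts.

\begin{proposition}\label{known}
Let $d\ge4$ and assume {\rm(I)} or {\rm(E)}.
\begin{enumerate}
\item[(1)] For $\PP_0$-a.e.\ $\omega$, the process $Y^R_t:=Y_{R^2t}/R$ converges in law, as $R\to\infty$, to a Brownian motion $\mathsf B$ with covariance $\Sigma$.
\item[(2)] There are $c_0,\delta\in(0,1)$ and stationary radii $\mathfrak r_x\ge1$, with $\PP_0(\mathfrak r_0>n)\le Ce^{-cn^\delta}$, such that
\begin{equation}\label{green}
c_0|x-y|^{2-d}\le g(x,y)\le c_0^{-1}|x-y|^{2-d}
\end{equation}
for $x,y\in\CC$ with $|x-y|\ge\mathfrak r_x$. Under {\rm(E)} one may take $\mathfrak r_x=1$, and $g(x,x)\asymp1$.
\item[(3)] Under {\rm(I)}, $|z|^{d-2}g(0,z)$ tends $\PP_0$-a.s.\ to a positive constant as $z\to\infty$ in $\CC$.
\end{enumerate}
\end{proposition}

For (I) see \cite[Theorems~1.1 and~1.2]{ABDH}. For (E) see \cite{SS,ADS} and integrate the heat-kernel bounds of \cite{Del}. We also use the standard fact that the environment seen from $Y$ is reversible and ergodic under $\PP_0$, jointly with the increments of $Y$; see \cite{DFGW}.

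\begin{proof}[Proof of Theorem~\ref{T1} for $d\ge5$]
Since $g(0,0)\ge g(0,y)$, we have
\begin{equation}\label{capmom}
\cp(0)\le C\mathfrak r_0^{\,d-2},
\end{equation}
so $\cp(0)$ has all moments. By \eqref{green}, $\sum_zH(0,z)^2<\infty$ a.s. Two independent walks from $0$ thus meet at finitely many pairs of times. Consider a maximal such pair and apply the Markov property at each fixed pair of times. This gives a site from which, with positive probability, two walks meet only at the times $(0,0)$. By stationarity, the origin is such a site with positive probability.

Extend $Y$ to a two-sided stationary process. Call a holding interval a \emph{cut} if the earlier range, the current site and the later range are pairwise disjoint. By the above and ergodicity, cuts occur infinitely often in both directions. Erase loops between consecutive cuts. The last arrival times at the surviving sites form a stationary ergodic point process, which agrees with $\{\sigma_n\}$ after the first cut at a positive time. Its intensity is positive. It is at most the intensity of final departures from sites, namely $\E_0\cp(0)<\infty$. Hence $\sigma_n/n\to\kappa\in(0,\infty)$ a.s. As $\eta_n=Y_{\sigma_n}$, the claim follows from Proposition~\ref{known}(1).
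\end{proof}

From now on $d=4$. For an integer $m$, set
\begin{equation}
r_m:=2^{m^2},\qquad L:=\lceil(\log m)^3\rceil,\qquad K:=2^L,
\end{equation}
and let $\rho:=\lfloor e^{(\log m)^2}\rfloor$ under (I) and $\rho:=2$ under (E). We always take $m\ge m_*$ for a large constant $m_*$. The symbol $\eps_m$ denotes any quantity bounded in absolute value by $CK^{-c}$, where $c,C$ are deterministic positive constants that may change from line to line. Such quantities are called \emph{negligible}. They remain negligible after multiplication by a fixed power of $m\rho$. Note also that $K^Cr_{m-1}/r_m$ is negligible.

\begin{definition}
An environment is \emph{$m$-regular} if \eqref{green} holds for all $x,y\in\CC$ with $|x|\le r_m^3$ and $|x-y|\ge\rho$, and every ball of radius $\rho$ centered in $B(0,r_m^3)$ meets $\CC$.
\end{definition}

Under (E), the environment and all its shifts are $m$-regular. Under (I), a ball of radius $n$ misses $\CC$ with probability at most $Ce^{-cn}$ \cite{Grim}. A union bound gives
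\begin{equation}\label{irregular}
\PP(\omega\text{ is not $m$-regular})\le Cr_m^{12}e^{-c\rho^\delta}\le Ce^{-m}.
\end{equation}

For $x\in\CC$, define
\begin{equation}
\begin{aligned}
q_m(x)&:=q(x;r_m,r_{m+1}),&\qquad Q_m(x)&:=\textstyle\sum_{1\le k<m}q_k(x),\\
u_m(x)&:=\cp(x)^2p_3(x,r_m),&v_m(x)&:=\cp(x)\,p_2(x,r_m),
\end{aligned}
\end{equation}
and set $u_m=v_m:=0$ off $\CC$.

\begin{lemma}[Key Lemma]\label{key}
Let $\omega$ be $m$-regular and $x\in\CC\cap B(0,r_m^2)$.
\begin{enumerate}
\item[(a)] For $j=2,3$,
$$
p_j(x,r_{m+1})=\Bigl[1-\tbinom j2q_m(x)+O(Lm^{-2})\Bigr]p_j(x,r_m)+\eps_m.
$$
\item[(b)] For $r_m\le r<r'\le r_{m+1}$ we have $q(x;r,r')\le Cm^{-2}(1+\log(r'/r))$ and
$$
q(x;r,r')=\bigl(1+O(m^{-1})\bigr)\sum_{z\in A(x;r,r')}g(x,z)^2u_m(z)+\eps_m.
$$
In particular, $q_m(x)\le C/m$.
\item[(c)] Some $z\in\CC\cap B(x,r_{m+1})$ has $p_3(z,r_m)\ge c\rho^{-12}m^{-2}$.
\item[(d)] For $r\le r_{m-1}$,
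$$
1-q(x;r,r_{m+1})=\bigl(1-q(x;r,r_m)\bigr)\bigl(1-q_m(x)\bigr)+O(Lm^{-2}).
$$
\end{enumerate}
\end{lemma}

\begin{corollary}\label{cor}
Let $\omega$ be $m$-regular for all $m\ge k$, and let $x\in\CC\cap B(0,r_k^2)$. Then
\begin{equation}\label{normalized}
p_j(x,r_m)\exp\Bigl\{\tbinom j2\bigl(Q_m(x)-Q_k(x)\bigr)\Bigr\},\qquad m\ge k,
\end{equation}
converges as $m\to\infty$ and stays between $c\,p_j(x,r_k)-|\eps_k|$ and $C$.
\end{corollary}

\begin{proof}
The exponential is at most $m^C$ by (b). So (a) shows that the sequence $y_m$ in \eqref{normalized} obeys $y_{m+1}=(1+O(Lm^{-2}))y_m+\eps_m$. Both errors are summable.
\end{proof}

For large $k$, the lower bound is positive at a site supplied by (c) at level $k$. This holds for both values of $j$, because $p_2\ge p_3$. The next proposition identifies $Q_m$.

\begin{proposition}[Solution of the flow]\label{flow}
The sequence $Q_m(0)-\frac23\log m$ has a finite limit $\PP_0$-a.s. Moreover, $\sup_mm^2\,\E v_m(0)^3<\infty$ and, a.s.,
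\begin{equation}\label{L3}
\limsup_{m\to\infty}\,\sup_{R\ge r_m}\,R^{-4}\sum_{|z|\le R}m^2v_m(z)^3<\infty.
\end{equation}
\end{proposition}

The last ingredient compares the length of $\eta$ with an additive functional of $Y$.

\begin{proposition}[Moment bound]\label{moment}
Let $f\colon\R^4\to[0,1]$ be supported in $B(0,M)$. Let $m$ be large, let $\omega$ be $m$-regular with $0\in\CC$, and let $r_m\le R\le r_{m+1}$. Then, with constants depending on $M$,
\begin{multline}
E^0\biggl[\Bigl(\sum_{z\in\eta}f(z/R)-\int_0^\infty f(Y_t/R)v_m(Y_t)\,dt\Bigr)^2\biggr]\\
\le\frac Cm\Bigl(\max_y\sum_{|z|\le MR}\frac{v_m(z)}{(1+|z-y|)^2}\Bigr)^2+\eps_mR^4.
\end{multline}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T2} from the Key Lemma and Proposition~\ref{flow}]
By \eqref{irregular}, Corollary~\ref{cor} and Proposition~\ref{flow}, the sequences $m^{2/3}p_2(x,r_m)$ and $m^2p_3(x,r_m)$ converge a.s.\ for every $x\in\CC$. Both limits are positive at some site, and so they are positive at the origin with positive probability. Since $\log r_m=m^2\log2$, monotonicity in $r$ gives the first claim.

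For \eqref{universal}, let $r_{k-2}<r\le r_{k-1}$ and $r_m\le r^\theta<r_{m+1}$, so that $m/k\to\sqrt\theta$. Iterating (d), and using (b) for the end pieces, we get $1-q(0;r,r^\theta)=e^{-(Q_m(0)-Q_k(0))}+o(1)\to\theta^{-1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1} for $d=4$ from Propositions~\ref{flow} and~\ref{moment}]
Let $v:=\lim m^{2/3}v_m$. By Theorem~\ref{T2} and Fatou's lemma, $\E v(0)^3<\infty$ and $\bar v:=\E_0v(0)\in(0,\infty)$. Fix a continuous $f$ as in Proposition~\ref{moment}, and define $m$ by $r_m\le R<r_{m+1}$.

By H\"older's inequality and \eqref{L3}, the maximum in Proposition~\ref{moment} is $O(R^2m^{-2/3})$. So the right-hand side there is $o(R^4m^{-4/3})$. Next, for each $\epsilon>0$, the density of sites with $\sup_{i\ge k}|i^{2/3}v_i-v|>\epsilon$ tends to zero as $k\to\infty$, by the spatial ergodic theorem. Together with \eqref{L3}, this gives
$$
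\sum_{|z|\le MR}|m^{2/3}v_m(z)-v(z)|^{5/2}=o(R^4).
$$
Since $g(0,z)\le C(\omega)(1+|z|)^{-2}$, H\"older's inequality yields
$$
\sum_{|z|\le MR}g(0,z)\,|m^{2/3}v_m(z)-v(z)|=o(R^2).
$$
We may thus replace $m^{2/3}v_m$ by $v$ in the time integral.

The last exit time of $Y^R$ from any fixed ball is tight, by Proposition~\ref{known}(1) and the hitting bound in Lemma~\ref{pot}(i) below. The ergodic theorem along the walk, and tightness of $Y^R$ with a continuous limit, then allow us to replace $v$ by $\bar v$. With $\lambda_R:=R^{-2}m^{2/3}\sum_n\delta_{\sigma_n/R^2}$, we obtain
\begin{equation}\label{occupation}
\int f(Y^R_t)\,\lambda_R(dt)-\bar v\int f(Y^R_t)\,dt\longrightarrow0\quad\text{in $P^0$-probability.}
\end{equation}

Take any sequence $R\to\infty$. After passing to a subsequence and a Skorokhod representation, the following hold a.s.: $Y^R\to\mathsf B$ locally uniformly, the last exit times from each ball stay bounded, and \eqref{occupation} holds for a countable dense family of $f$. Then $\lambda_R$ is locally bounded, and every vague limit has the same image under $\mathsf B$ as $\bar v\,dt$. Four-dimensional Brownian motion is injective, so this limit is $\bar v\,dt$.

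Hence $\lambda_R([0,t])\to\bar vt$ locally uniformly, in probability. Taking $R^2:=a_n$ and inverting, we get $\sigma_{\lfloor nt\rfloor}/a_n\to\kappa t$ in the same sense, where $1/\kappa:=(2\log2)^{1/3}\bar v$. It remains to recall that $\eta_n=Y_{\sigma_n}$.
\end{proof}

\section{Proof of Key Lemma}\label{s3}

In this section and the next, $\omega$ is a fixed $m$-regular environment. Partition $\Z^4$ into cubes of side $10\rho$, called \emph{cells}. The following estimates are proved in Section~\ref{s7}.

\begin{lemma}\label{pot}
Let $y\in\CC\cap B(0,3r_m^2)$, $w\in\CC$ and $\rho\le\ell\le r_m^2$.
\begin{enumerate}
\item[(i)] We have $g(y,w)\ge c(\rho+|y-w|)^{-2}$ and $P^w(X\text{ hits }B(y,\ell))\le C\ell^2|w-y|^{-2}$. The cell of $y$ has capacity of order $\rho^2$. In particular, $\cp(y)\le C\rho^2$ and $H(w,y)\le C\rho^2(1+|w-y|)^{-2}$.
\item[(ii)] There is $\gamma>0$ such that, if $C\ell\le\ell'\le r_m^2$ and $h\ge0$ is harmonic in $B(y,\ell')$, the oscillation of $h$ on $B(y,\ell)$ is at most $C(\ell/\ell')^\gamma\min_{B(y,\ell)}h$.
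\item[(iii)] If $\ell\ge r_m^{1/2}$, then $E^w[\cp(X\cap B(y,\ell))^2]\le C\ell^4m^{-4}$.
\end{enumerate}
\end{lemma}

\subsection{Four tools}\label{tools}

\emph{Bridges.} The \emph{bridge} from $y$ to $y'$ is the random finite path from $y$ to $y'$ whose law is the product of the transition probabilities, divided by $G(y,y')$. Its reversal is the bridge from $y'$ to $y$. After a stopping time it continues as a bridge to $y'$. It hits a set $F$ with probability
\begin{equation}\label{bridge}
E^y\bigl[g(X_{T_F},y');\,T_F<\infty\bigr]/g(y,y'),
\end{equation}
where $T_F$ is the hitting time. If $W$ is a walk from $y$, or a bridge from $y$ to $y'\ne y$, a last-exit decomposition gives
\begin{equation}\label{noreturn}
P(W\text{ avoids $F$ at positive times})=P(W^\circ\cap F=\emptyset)/G(y,y),\qquad y\in F.
\end{equation}

\smallskip
\emph{Meetings.} Let $B=B(y,\ell)$ be as in Lemma~\ref{pot}(iii). Call a random path \emph{spread in $B$} if it hits every $F\subset B$ with probability at most $C\ell^{-2}\cp F$. By \eqref{green}, a walk started outside $B(y,2\ell)$ is spread. So is a bridge with both ends outside $B(y,4\ell)$: apply \eqref{bridge} from its point of entry into $B(y,3\ell)$. Independent spread paths $W,W'$ satisfy
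\begin{equation}\label{meet}
P(W\cap W'\cap B\ne\emptyset)\le Cm^{-2}.
\end{equation}
Indeed, let $S$ be an independent walk from $y$. By Lemma~\ref{pot}(i), it hits $F\subset B$ with probability at least $c\ell^{-2}\cp F$. So $W$ can be replaced by $S$ at the cost of a constant. Conditioning on $S$, the resulting probability is at most $C\ell^{-2}E\cp(S\cap B)\le Cm^{-2}$.

\smallskip
\emph{Locality.} Say that a path started in $B(x,r)$ \emph{escapes cleanly} from this ball if, for $i=0,\dots,3$, it never returns to $B(x,2K^ir)$ after leaving $B(x,K^{i+1}r)$. For a walk, this fails with negligible probability. For a cleanly escaping path $S$, the sets $S^\circ\cap B(x,r)$ and $\LE(S)\cap B(x,r)$ do not change when $S$ is stopped on leaving $B(x,K^2r)$. Indeed, every later loop is rooted outside $B(x,Kr)$, so it erases only visits made after the first exit from that ball.

\smallskip
\emph{Reversal.} For a finite path $w$, let $\BE(w)$ be the reversal of the loop-erasure of the reversed path. There is a bijection $\Theta$ of finite paths that preserves the endpoints and the multiset of directed edges, and satisfies
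\begin{equation}
\BE(\Theta w)=\LE(w).
\end{equation}
This is due to Lawler \cite[Section~7.2]{Lbook}. One way to see it is to treat the transition probabilities as formal variables. For a self-avoiding $\beta$, the paths with $\LE=\beta$ and those with $\BE=\beta$ have the same generating function, namely the weight of $\beta$ times $\det(G(x,y))_{x,y\in\beta}$.

\subsection{Decoupling of scales}
Below, $x,z\in\CC\cap B(0,2r_m^2)$ and $j\in\{2,3\}$. We first show that $p_j$ varies slowly.

\begin{lemma}\label{slow}
For $r_{m-2}\le r\le r'\le r_{m+1}$,
$$
0\le p_j(x,r)-p_j(x,r')\le Cm^{-2}\bigl(1+\log(r'/r)\bigr)p_j(x,r)+\eps_m.
$$
\end{lemma}

\begin{proof}
The difference is at most the probability that avoidance holds in $B(x,r/K^3)$ and two of the walks meet in $A(x;r,r')$. By locality, the first event is determined, up to a negligible error, by the walks stopped on leaving $B(x,r/K)$. Cover the annulus by $O(1+\log(r'/r))$ balls $B(y,|y-x|/10)$, and apply \eqref{meet} to the continuations. This gives
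\begin{equation}\label{delay}
p_j(x,r)-p_j(x,r')\le Cm^{-2}\bigl(1+\log(r'/r)\bigr)p_j(x,r/K^3)+\eps_m.
\end{equation}
The argument applies to all $r\ge r_m^{2/3}$.

Put $y_i:=p_j(x,rK^{3(i-L)})$ for $-1\le i\le L$. By \eqref{delay}, $y_i-y_{i+1}\le\frac14y_{i-1}+\eps_m$, that is,
$$
y_i-2y_{i+1}\le\tfrac12(y_{i-1}-2y_i)+\eps_m.
$$
Iteration gives $y_{L-1}-2y_L\le2^{-L}+\eps_m$. Thus $p_j(x,r/K^3)\le2p_j(x,r)+\eps_m$, which we insert in \eqref{delay}.
\end{proof}

The far part of $\LE(S)$ need not be a function of the far part of $S$. The next lemma shows that it can be treated as one in distribution.

\begin{lemma}\label{decouple}
Let $r:=r_m/K^4$ and let $S$ be a walk from $y\in B(x,r)$. Up to a negligible error in total variation, the restrictions of $(S^\circ,\LE(S))$ to $B(x,r)$ and to $A(x;r_m,r_{m+1})$ are independent, and the law of the second does not depend on $y$.
\end{lemma}

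\begin{proof}
By locality we may stop $S$ at its exit time $T$ from $B(x,K^2r_{m+1})$, and replace $S^\circ$ by $S$ in the annulus. Let $\tau_i$ be the exit time from $B(x,K^ir)$ and let $\beta:=\LE(S[0,\tau_2])$. Let $k$ be the least index with $\beta_k\in S[\tau_2,T]$, and let $\sigma$ be the time of the last visit to $\beta_k$. Then $\LE(S[0,T])$ is $\beta[0,k]$ followed by $\LE(S[\sigma,T])$.

Let $S'$ be $S[0,\sigma]$ followed by $\Theta(S[\sigma,T])$. Given $S[0,\sigma]$ and $k$, the admissible continuations are those that avoid $\beta[0,k]$ at positive times and leave the large ball at their last step. This class is invariant under $\Theta$, and $S'$ has the same $\beta$, $k$ and $\sigma$ as $S$. So $S\mapsto S'$ is a weight-preserving bijection. Thus $S'$ has the law of $S[0,T]$. It also has the same range, and it agrees with $S$ up to time $\tau_2$.

Assume that $S$ and $S'$ escape cleanly from $B(x,r)$, and let $\tau_i'$ be the exit times of $S'$. The first restriction is a function of $S'[0,\tau_2']$. Outside $B(x,r_m)$, the set $\LE(S[0,T])$ coincides with $\BE(S'[\sigma,T])$, and $\sigma<\tau_3'$. In the backward erasure, the piece $S'[\sigma,\tau_3']$ is processed last, and it lies in $B(x,2K^3r)$. It can only erase visits that $S'$ makes before some visit to that ball. These precede $\tau_4'$, and so lie in $B(x,r_m)$. Hence the second restriction is that of the range and the backward erasure of $S'[\tau_3',T]$.

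Finally, apply Lemma~\ref{pot}(ii) to the exit distribution of $B(x,K^3r)$. The conditional law of $S'(\tau_3')$ given $S'[0,\tau_2']$ is within $\eps_m$ of a law that depends neither on the conditioning nor on $y$. The Markov property finishes the proof.
\end{proof}

We also need to recognize $p_j$ when the paths are sent through distant points. Let $F\subset\CC\setminus\{z\}$ have at most two elements, with all mutual distances in $F\cup\{z\}$ lying in $[r_m/K,Kr_{m+1}]$. A \emph{leg} is either a walk from $z$, or a concatenation of independent bridges from $z$ through distinct points of $F$, possibly followed by a walk. For a leg $W$, let $W^\circ$ be the set of sites visited after the last visit of its \emph{first piece} to $z$. Then \eqref{noreturn} remains valid. Put
$$
D:=B(z,K^2r_{m+1})\setminus\bigcup_{y\in F}B(y,r_{m-1}).
$$
By \eqref{bridge}, \eqref{green} and Lemma~\ref{pot}(i), the following events have negligible probability:
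\begin{equation}\label{stray}
\begin{minipage}{0.85\textwidth}
a piece that does not have $y\in F\cup\{z\}$ as an endpoint hits $B(y,K^4r_{m-1})$; a bridge piece leaves $B(z,K^2r_{m+1})$.
\end{minipage}
\end{equation}
For the first, note that a bridge from $y_1$ to $y_2$ hits $B(y,\ell)$ with probability at most $C\ell^2(|y_1-y|^{-1}+|y_2-y|^{-1})^2$.

\begin{lemma}\label{legs}
Let $W_1,\dots,W_j$ be independent legs and let $B(z,r_{m-1})\subset D_{il}\subset D$. Then
$$
P\bigl(W_i^\circ\cap\LE(W_l)\cap D_{il}=\emptyset\text{ for all }l<i\bigr)=\bigl(1+O(m^{-1})\bigr)p_j(z,r_m)+\eps_m.
$$
\end{lemma}

\begin{proof}
Let $r\in\{r_{m-1},r_{m-1}/K^3\}$. By \eqref{bridge} and \eqref{stray}, the legs escape cleanly from $B(z,r)$ except with negligible probability. Stop a leg when it leaves $B(z,K^2r)$, at a point $w$. If its first piece is a bridge to $y$, its density with respect to the stopped walk is $g(w,y)/g(z,y)$. This is $1+\eps_m$ by Lemma~\ref{pot}(ii). By locality, avoidance in $B(z,r)$ therefore has probability $p_j(z,r)+\eps_m$. This gives the upper bound $p_j(z,r_{m-1})+\eps_m$.

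For the lower bound, cover $D\setminus B(z,r_{m-1})$ by $O(m)$ balls, each with radius one tenth of the distance from its center to $F\cup\{z\}$. After leaving $B(z,r_{m-1}/K)$, the legs are conditionally spread in each of these balls. By \eqref{meet}, the probability of avoidance in $B(z,r_{m-1}/K^3)$ together with a meeting in one of them is at most $Cm^{-1}p_j(z,r_{m-1}/K^3)+\eps_m$. Subtract this from $p_j(z,r_{m-1})$, and apply Lemma~\ref{slow} to both bounds.
\end{proof}

\subsection{The flow}

\begin{proof}[Proof of Key Lemma]
(a) Let $r:=r_m/K^4$. Ignoring collisions in $A(x;r,r_m)$ changes $p_j(x,r_{m+1})$ by at most
$$
p_j(x,r)-p_j(x,r_m)\le CLm^{-2}p_j(x,r_m)+\eps_m,
$$
by Lemma~\ref{slow}. After this change, Lemma~\ref{decouple} factors the probability, up to $\eps_m$, into $p_j(x,r)$ times the probability of no collision in $A(x;r_m,r_{m+1})$.

Each pair collides in this annulus with probability $q_m(x)+\eps_m$. Two different pairs share exactly one walk $S$. Cover the annulus by $O(m)$ balls as before. For two such balls $B,B'$ of radii $\ell,\ell'$, the two other walks meet $S$ in $B$ and $B'$ respectively with probability at most
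$$
C(\ell\ell')^{-2}E\bigl[\cp(S\cap B)\cp(S\cap B')\bigr]\le Cm^{-4},
$$
by Lemma~\ref{pot}(iii). Inclusion-exclusion shows that the probability of no collision is $1-\binom j2q_m(x)+O(m^{-2})$. This proves (a).

(d) Argue in the same way. By \eqref{meet}, ignoring $A(x;r_m/K^4,r_m)$ costs $O(Lm^{-2})$, and Lemma~\ref{decouple} applies to the rest.

(b) The upper bound follows from \eqref{meet}. Write $A:=A(x;r,r')$, and let $z$ be the first site of $\LE(S_1)\cap A$ visited by $S_2$. We have $z\in\LE(S_1)$ if and only if there is $n$ with
\begin{equation}\label{survive}
S_1(n)=z\quad\text{and}\quad S_1[n+1,\infty)\cap\LE(S_1[0,n])=\emptyset.
\end{equation}
This $n$ is unique, and $\LE(S_1)$ is the concatenation of the loop-erasures of the two parts. Cut $S_1$ at time $n$ and $S_2$ at its first visit to $z$. Reverse both initial parts, applying $\Theta$ to that of $S_1$. Since $G(x,z)/G(z,z)=g(x,z)\cp(z)$, two applications of \eqref{noreturn} give
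\begin{multline*}
q(x;r,r')=\sum_{z\in A}g(x,z)^2\cp(z)^2\\
\times P\Bigl(W_2^\circ\cap\LE(W_1)=\emptyset,\ W_3^\circ\cap\bigl(\LE(W_1)\cup\LE(W_2)\bigr)\cap A=\emptyset\Bigr).
\end{multline*}
Here $W_1,W_3$ are bridges from $z$ to $x$, $W_2$ is a walk from $z$, and all three are independent. The sites with $B(z,r_{m-1})\not\subset A$ contribute at most $C\rho^4r_{m-1}/r_m$, which is negligible. For the others, take $F=\{x\}$. By \eqref{stray}, the first avoidance condition may be restricted to $D$. Lemma~\ref{legs} now gives (b).

(c) We use the exchange argument of Lyons, Peres and Schramm~\cite{LPS}. Let $A':=A(x;Kr_m,r_{m+1}/K)$ and $N:=|S_1\cap S_2\cap A'|$. Subadditivity of capacity and Cauchy-Schwarz show that $\sum\cp(z)^2\ge c$ over each cell. So, by Lemma~\ref{pot}(i),
$$
EN\ge c\rho^{-4}m,\qquad EN^2\le4EN\max_{z\in A'}\sum_{z'\in A'}H(z,z')^2\le C\rho^4m^2EN.
$$
For a site $z$ counted by $N$, let $\beta$ be the loop-erasure of $S_1$ up to its first visit to $z$. Let $k_i$ be the least index of $\beta$ visited by $S_i$ from its first visit to $z$ onwards. Given the pasts, the two futures are i.i.d., so $k_2\le k_1$ with conditional probability at least $\frac12$. By Cauchy-Schwarz, some $z$ has this property with probability at least $(EN)^2/(4EN^2)\ge c\rho^{-8}/m$.

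In that case $\beta_{k_2}\in\LE(S_1)\cap S_2$. This site is visited by $S_1$ before $z$ and by $S_2$ after $z$. It therefore lies in $A(x;r_m,r_{m+1})$, unless one of the walks backtracks by a factor $K$ at an end of the annulus, which has negligible probability. Hence $q_m(x)\ge c\rho^{-8}/m$. Compare this with (b), using $\sum g(x,z)^2\cp(z)^2\le C\rho^4m$ over the annulus.
\end{proof}

\section{Moment bound on the length}\label{s4}

\begin{proof}[Proof of Proposition~\ref{moment}]
Let $\mathsf t(z)$ be the total time spent by $Y$ at $z$. Then
\begin{equation}\label{m0}
E^0[\mathsf t(z)\mathsf t(z')]=\Gamma(z,z'):=g(0,z)g(z,z')+g(0,z')g(z',z).
\end{equation}
We expand the square of $\sum_zf(z/R)(\1_{\{z\in\eta\}}-v_m(z)\mathsf t(z))$ into a sum over pairs $z,z'\in B(0,MR)$. Each pair contributes at most $2H(0,z)H(z,z')+2H(0,z')H(z',z)$. By Lemma~\ref{pot}(i), the pairs with $\min\{|z|,|z'|,|z-z'|\}<R/K$ contribute $\eps_mR^4$ in total. For the remaining pairs we claim that
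\begin{align}
E^0\bigl[\1_{\{z\in\eta\}}\mathsf t(z')\bigr]&=\Gamma(z,z')\bigl[(1+O(m^{-1}))v_m(z)+\eps_m\bigr],\label{m1}\\
P^0(z,z'\in\eta)&\le\Gamma(z,z')\bigl[(1+Cm^{-1})v_m(z)v_m(z')+\eps_m\bigr].\label{m2}
\end{align}
Given \eqref{m0}--\eqref{m2}, the main terms cancel. Each such pair then contributes at most $\Gamma(z,z')[Cm^{-1}v_m(z)v_m(z')+\eps_m]$, and summing with the help of \eqref{green} proves the proposition.

For \eqref{m1}, cut the path as in \eqref{survive} and reverse the initial part, using $\Theta$. This does not change the number of visits to $z'$. By \eqref{noreturn}, the visits to $z'$ after the cut contribute
$$
g(0,z)g(z,z')\cp(z)\,P\bigl(W_2^\circ\cap\LE(W_1)=\emptyset\bigr),
$$
with legs $W_1\colon z\to0$ and $W_2\colon z\to z'\to\infty$. The visits before the cut give the same expression with prefactor $g(0,z')g(z',z)\cp(z)$ and legs $W_1\colon z\to z'\to0$ and $W_2\colon z\to\infty$. In both cases one leg is finite, and each point of $F=\{0,z'\}$ is an endpoint of pieces of only one leg. By \eqref{stray}, meetings outside $D$ are negligible. Lemma~\ref{legs} gives \eqref{m1}.

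For \eqref{m2}, suppose that $z$ precedes $z'$ on $\eta$, and cut the path at the last visits to these sites. Let $V_1\colon0\to z$ and $V_2\colon z\to z'$ be bridges and $V_3$ a walk from $z'$, all independent. Keep only the conditions that $V_{i+1}$ avoids $\LE(V_i)$ at positive times, for $i=1,2$. Apply $\Theta$ to $V_1$ and $V_2$, and factor out the initial loops of $V_2$ and $V_3$. This bounds the probability by
$$
g(0,z)g(z,z')\cp(z)\cp(z')\,P\bigl(V_2^\circ\cap\BE(V_1)=\emptyset,\ V_3^\circ\cap\BE(\widehat V_2)=\emptyset\bigr),
$$
where $\widehat V_2$ is the part of $V_2$ from its last visit to $z$ onwards.

Restrict the two conditions to $B(z,r_{m-1})$ and $B(z',r_{m-1})$. By locality, up to a negligible error they involve $V_2$ only through two segments. One is $V_2$ run until it leaves $B(z,K^2r_{m-1})$, at a point $w$. The other is the reversal of $V_2$ run until it leaves $B(z',K^2r_{m-1})$, at a point $w'$. Their joint density with respect to two independent stopped walks is $g(w,w')/g(z,z')$, which is $1+\eps_m$ by Lemma~\ref{pot}(ii). So the last probability is at most $p_2(z,r_{m-1})p_2(z',r_{m-1})+\eps_m$. Lemma~\ref{slow} and the symmetric case give \eqref{m2}.
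\end{proof}

\section{Solving the flow: independent conductances}\label{s5}

\begin{proof}[Proof of Proposition~\ref{flow} under {\rm(I)}]
We first approximate $q_m(0)$ by a local function of $\omega$. Let $r:=r_m/K^4$, and start two independent walks from a non-isolated site $y\in A(0;r/2,r)$. Consider the event that both leave $B(0,K^2r_{m+1})$ before hitting $B(0,r_{m-1})$ and that, when they are stopped there, the second meets the loop-erasure of the first in $A(0;r_m,r_{m+1})$. Let $\tilde q_m$ be the maximum of its probability over $y$ (zero if there is no such $y$), truncated at the bound $C/m$ of Lemma~\ref{key}(b). The variables $\tilde q_m$, with $m$ in a fixed class modulo $3$, depend on disjoint sets of edges. Set $\tilde q_m:=0$ for $m<m_*$.

Let $m_0\ge m_*$ be the least integer such that, for all $m\ge m_0$, the environment is $m$-regular and no finite cluster crosses $A(0;r_m,r_{m+1})$. By \eqref{irregular} and the exponential tail of the radius of a finite cluster~\cite{Grim}, $m_0$ has all moments. On $\{0\in\CC\}$, Lemma~\ref{decouple} and locality give $q_m(0)=\tilde q_m+\eps_m$ for $m\ge m_0$.

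Since $\sum m^{-2}<\infty$, the series $\sum(\tilde q_m-\E\tilde q_m)$ converges a.s. By the inequalities of Hoeffding and Doob, the supremum $Z$ of the absolute values of its partial sums has all exponential moments. Put $\bar Q_m:=\sum_{k<m}\E\tilde q_k$. Then $Q_m(0)-\bar Q_m$ converges a.s. By Corollary~\ref{cor}, the sequence $p_j(0,r_m)\exp\{\binom j2\bar Q_m\}$ converges and is bounded by $Cm_0^Ce^{3Z}$. In view of \eqref{capmom},
\begin{equation}\label{dominated}
\sup_mu_m(0)e^{3\bar Q_m}\quad\text{and}\quad\sup_mv_m(0)e^{\bar Q_m}\quad\text{have all moments.}
\end{equation}

The limit $u:=\lim u_me^{3\bar Q_m}$ is positive at some site, so $0<\E u(0)<\infty$. Apply the spatial ergodic theorem to $u$ and to $\sup_{k\ge m}|u_ke^{3\bar Q_k}-u|$. It follows that the average of $u_me^{3\bar Q_m}$ over $B(0,R)$ tends a.s.\ to $\E u(0)$ as $m,R\to\infty$. Lemma~\ref{key}(b), Proposition~\ref{known}(3) and summation by parts now give
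$$
q_m(0)\sim c\,m\,e^{-3\bar Q_m}\sim c(\omega)\,m\,e^{-3Q_m(0)},\qquad0<c(\omega)<\infty.
$$
Thus $e^{3Q_{m+1}(0)}-e^{3Q_m(0)}\sim3c(\omega)m$, and so $e^{3Q_m(0)}\sim\frac32c(\omega)m^2$. This is the first claim. It implies $e^{\bar Q_m}\asymp m^{2/3}$, and the other two claims follow from \eqref{dominated} and the ergodic theorem.
\end{proof}

\section{Solving the flow: ergodic conductances}\label{s6}

Assume (E). The Key Lemma now holds uniformly in $x\in\Z^4$. For $n\in I_m:=\{m^2,\dots,(m+1)^2-1\}$, define
$$
h_n(x):=\sum_{z\in A(x;2^n,2^{n+1})}g(x,z)^2u_m(z).
$$
By Lemma~\ref{key}(b),
\begin{equation}\label{qh}
q_m=\sum_{n\in I_m}h_n+O(m^{-2}).
\end{equation}
Applying Lemma~\ref{key}(b) at level $m-1$ to the annuli $A(x;r_{m-1},10r_{m-1})$, and using $u_m\le u_{m-1}$, we see that
\begin{equation}\label{apriori}
\text{$u_m$ has average at most $Cm^{-2}$ on every cube of side at least $r_{m-1}$.}
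\end{equation}
Since $u_m\le C$, Lemma~\ref{pot}(ii) gives
\begin{equation}\label{flat}
h_n(x)-h_n(y)=\eps_m,\qquad|x-y|\le2r_{m-1},\ n\in I_m.
\end{equation}

Fix a large $k$. By Lemma~\ref{key}(c) and Corollary~\ref{cor}, every $x$ is within distance $r_{k+1}$ of a site $z$ with $u_m(z)\ge ce^{-3Q_m(z)}$ for all $m\ge k$. By \eqref{qh} and \eqref{flat}, $|Q_m(x)-Q_m(z)|\le C$. Hence \eqref{apriori} holds for $e^{-3Q_m}$ as well. Corollary~\ref{cor} gives $v_m\le Ce^{-Q_m}$, so the last two claims of Proposition~\ref{flow} follow. We also obtain
\begin{equation}\label{fatou}
\sup_m\E\bigl[m^2e^{-3Q_m(0)}\bigr]<\infty.
\end{equation}
It now suffices to prove the one-sided bound
\begin{equation}\label{onesided}
\sum_m\Bigl(q_m(0)-\frac2{3m}\Bigr)_+<\infty\qquad\text{a.s.}
\end{equation}
Indeed, $Q_m(0)-\frac23\log m$ then converges in $[-\infty,\infty)$, and Fatou's lemma applied to \eqref{fatou} excludes $-\infty$.

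\subsection{Local effective coefficients}
Independently of $\omega$, choose nested partitions of $\Z^4$ into cubes of side $2^n$, $n\ge0$, with uniformly distributed offsets. From now on $\E$ includes this randomness. Let $\av F_n(x)$ be the average of a field $F$ over the cube of side $2^n$ containing $x$. If $F$ is jointly stationary and integrable, then $\av F_n(0)$ is a reverse martingale. A field written without an argument inside $\E$ is evaluated at $0$.

Write $\nabla_jf(x):=f(x+e_j)-f(x)$ and $\omega_j(x):=\omega_{x,x+e_j}$. Let $\Phi_1,\dots,\Phi_4$ be the harmonic coordinates (see, e.g., \cite{Bis}). These are $\omega$-harmonic functions with stationary square-integrable gradients. The pair of matrices
$$
\Xi:=\bigl((\nabla_j\Phi_i)_{ji},\,(\omega_j\nabla_j\Phi_i)_{ji}\bigr)
$$
has mean $\bar\Xi=(\mathrm{Id},\bar a)$, where $\bar a$ is positive definite. Put $\Xi_n:=\av\Xi_n$ and $V_n:=\E|\Xi_n|^2$. Then $\Xi_n(0)\to\bar\Xi$ a.s., and
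\begin{equation}\label{orth}
\E|\Xi_n-\Xi_N|^2=V_n-V_N,\qquad n\le N.
\end{equation}

Fix a small $\delta_0>0$. For $\xi=(\xi',\xi'')$ within distance $\delta_0$ of $\bar\Xi$, put $a(\xi):=\xi''(\xi')^{-1}$. Let $\bar g_\xi$ be the fundamental solution of $-\sum a_{ji}(\xi)\partial_j\partial_i$ on $\R^4$, and let
$$
b(\xi):=\int_{1<|y|\le2}\bar g_\xi(y)^2\,dy.
$$
Extend $b$ to all $\xi$ as a positive function such that $b$ and $1/b$ are bounded in $C^2$. Define the fields
$$
b_n:=b(\Xi_n),\qquad\chi_n:=\1_{\{|\Xi_n-\bar\Xi|\le\delta_0\}},\qquad U_n:=\av{u_m}_n\quad(n\in I_m).
$$
The following estimate is proved in Section~\ref{s8}. It has a polynomial rate, although $\Xi_n$ may converge arbitrarily slowly.

\begin{lemma}\label{most}
There is $c>0$ such that $\sum_{n\in I_m}\E\bigl[\chi_n|h_n-b_nU_n|\bigr]\le Cm^{-1-c}$.
\end{lemma}

\subsection{The one-sided bound}

\begin{proof}[Proof of \eqref{onesided} from Lemma~\ref{most}]
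Fix $M$ and $N\in I_M$, and put $w_m:=\av{u_m}_N$ for $m\le M$. By \eqref{apriori}, $w_m\le Cm^{-2}$. For $m<M$, Lemma~\ref{key}(a) and \eqref{qh} give
\begin{equation}\label{w1}
w_m-w_{m+1}=3\sum_{n\in I_m}\av{u_mh_n}_N+O(Lm^{-4}).
\end{equation}
By \eqref{flat}, we may replace $u_m$ here by $\av{u_m}_{(m-1)^2}$ at a negligible cost. This field is at most $Cm^{-2}$ everywhere. Since $\chi_nb_nU_n$ is constant on the cubes of side $2^n$,
\begin{equation}\label{w2}
\av{u_mh_n}_N\ge\av{\chi_nb_nU_n^2}_N-Cm^{-2}\av{\chi_n|h_n-b_nU_n|}_N+\eps_m.
\end{equation}
Completing the square, and using \eqref{apriori} where $\chi_n=0$, we have
\begin{equation}\label{w3}
\chi_nb_nU_n^2\ge\frac{2U_n}{3m^2}-\frac1{9m^4b_n}-\frac C{m^4}(1-\chi_n).
\end{equation}

Let $\mathcal G_N:=\{|\Xi_N(0)-\bar\Xi|\le\delta_0/2\}$. On this event we have, at the origin,
\begin{equation}\label{w4}
\av{1-\chi_n}_N\le C\av{|\Xi_n-\Xi_N|^2}_N,\qquad\av{1/b_n}_N\le1/b_N+C\av{|\Xi_n-\Xi_N|^2}_N.
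\end{equation}
The first bound is Chebyshev's inequality. The second is Taylor's formula, in which the linear term vanishes because $\av{\Xi_n}_N=\Xi_N$. This cancellation is what will make the errors summable.

Combine \eqref{w1}--\eqref{w4}, and recall that $|I_m|=2m+1$. On $\mathcal G_N$, at the origin,
\begin{equation}\label{recursion}
w_{m+1}\le\Bigl(1-\frac4m\Bigr)w_m+\frac2{3m^3b_N}+\frac{\zeta_m}{m^3},
\end{equation}
where $\zeta_m\ge0$ and, by Lemma~\ref{most} and \eqref{orth},
$$
\E\zeta_m\le Cm^{-c}+C\sum_{k=m}^M\Delta_k,\qquad\Delta_k:=V_{k^2}-V_{(k+1)^2}\ge0.
$$
We may take $c<1$. Multiply \eqref{recursion} by $(m+1)^4$, use $(m+1)^4(1-4/m)\le m^4$, and sum over $m_*\le m<M$. This gives
$$
M^4w_M\le\frac{M^2}{3b_N}+C\sum_{m<M}m\,\zeta_m+CM.
$$
Since $w_M=U_N$, we conclude that
$$
\E\Bigl[\1_{\mathcal G_N}\Bigl(b_NU_N-\frac1{3M^2}\Bigr)_+\Bigr]\le CM^{-2-c}+CM^{-4}\sum_{k\le M}k^2\Delta_k.
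$$
The sum of the right-hand side over $N\in I_M$ and over $M$ is at most $C+C\sum_k\Delta_k\le C+CV_0<\infty$.

Almost surely, $\mathcal G_N$ occurs for all large $N$. Together with Lemma~\ref{most}, this shows that $\sum_m\sum_{n\in I_m}(h_n(0)-\frac1{3m^2})_+<\infty$ a.s. Now \eqref{onesided} follows from \eqref{qh}.
\end{proof}

\section{Green's function input: capacity bounds}\label{s7}

\begin{proof}[Proof of Lemma~\ref{pot}]
(i) The lower bound on $g$ follows from \eqref{green} and the minimum principle in $B(y,\rho)$. Evaluating $ge_F=1$ at a point of $F$ then gives $\cp F\le C\ell^2$ for $F\subset B(y,\ell)$. The hitting bounds follow from this and \eqref{green}. A cell contains a site of $\CC$ at distance at least $\rho$ from its inner boundary, which carries the equilibrium measure. Evaluating at that site shows that its capacity is at least $c\rho^2$. We record the consequence
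\begin{equation}\label{cellhit}
P^w(X\text{ hits }\square)\asymp\rho^2\bigl(\rho+\dist(w,\square)\bigr)^{-2}
\end{equation}
for every cell $\square\subset B(0,r_m^3)$.

(ii) This is the classical derivation of the Harnack inequality from Green's function bounds; cf.~\cite{GT}. Let $h\ge0$ be harmonic in $B:=B(y,C_1\ell)$, and let $g_B$ be the Green's function killed outside $B$. By balayage, $h=g_B\mu$ on $B(y,3\ell)$, for a measure $\mu\ge0$ on the inner boundary of that ball. Let $w\in B(y,\ell)$ and let $y'$ be in the support of $\mu$. If $C_1$ is large, then
$$
C\ell^{-2}\ge g_B(w,y')\ge g(w,y')-\sup_{w'\notin B}g(w',y')\ge c\ell^{-2}.
$$
Hence $\max h\le C\min h$ on $B(y,\ell)$. The usual iteration over the scales between $\ell$ and $\ell'$ gives (ii).

(iii) We use a version of Kac's moment bound. If $\mathsf F$ is a bounded, monotone, subadditive set function with $\mathsf F(\emptyset)=0$, then
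\begin{equation}\label{kac}
\sup_wE^w\mathsf F(X)^2\le2\bigl(\sup_wE^w\mathsf F(X)\bigr)^2.
\end{equation}
Indeed, put $\mathsf F_n:=\mathsf F(X[0,n])$ and $\mathsf F_{-1}:=0$. Then $\mathsf F_\infty^2\le2\sum_n(\mathsf F_n-\mathsf F_{n-1})\mathsf F(X[n,\infty))$, and the Markov property gives \eqref{kac}. So it suffices to show $E^w\cp(X\cap B(y,\ell))\le C\ell^2m^{-2}$.

Let $\rho\le R\le C\ell$. By \eqref{cellhit}, from any starting point, the expected number of visited cells that meet a given ball of radius $R$ is at most $CR^2/\rho^2$. For a walk from the center $w$ of the ball, the expected number visited before leaving $B(w,C_2R)$ is at least $cR^2/\rho^2$, if $C_2$ is large. By \eqref{kac} and the Paley--Zygmund inequality, the latter number exceeds $cR^2/\rho^2$ with probability at least $c$.

Suppose that the walk first enters a cell meeting $B(y,\ell)$ at a point $w$. Put $R_i:=(4C_2)^i\rho$. For each of the order $m^2$ indices with $R_i\le\ell$, run the above trial with $R=R_i$, starting at the first subsequent exit from $B(w,R_i)$. Each trial ends before the next begins. Call the cell \emph{good} if at least $cm^2$ trials succeed. For small $c$, a visited cell fails to be good with conditional probability at most $e^{-cm^2}$. So the visited cells that are not good have expected total capacity at most $C\ell^2e^{-cm^2}$.

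Let $\mu$ be the sum of the equilibrium measures of all visited cells in $B(y,C\ell)$. Its expected mass is at most $C\ell^2$. At a site $w'$ of a good cell, \eqref{cellhit} gives
$$
g\mu(w')\ge c\sum_i\rho^2R_i^{-2}\,\#\{\text{visited cells within distance $CR_i$ of $w'$}\}\ge cm^2.
$$
Integrate this against the equilibrium measure of the union of the good cells. The capacity of that union is thus at most $Cm^{-2}$ times the mass of $\mu$, which proves (iii).
\end{proof}

\section{Green's function input: homogenization at most scales}\label{s8}

\begin{proof}[Proof of Lemma~\ref{most}]
Let $J:=\lfloor\sqrt m\rfloor$ and $s:=m^\vartheta$, where $\vartheta>0$ is a small constant chosen at the end. We may assume that $m$ is large. For $n\in I_m$, put $\ell:=2^n$ and $\Lambda:=[-4s\ell,4s\ell]^4\cap\Z^4$. Define $\delta_n\ge0$ by
\begin{multline*}
\delta_n^2:=\frac1{|\Lambda|}\sum_{z\in\Lambda}\Bigl(|\Xi_{n-J}(z)-\Xi_n(0)|^2+m^4|\av{u_m}_{n-J}(z)-U_n(0)|^2\\
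+2^{-J}\bigl(1+|\Xi(z)|^2\bigr)\Bigr).
\end{multline*}

\emph{Step 1: $\delta_n$ is small for most $n$.} Let $F$ be $\Xi$ or $m^2\av{u_m}_{(m-1)^2}$. Conditionally on the partitions, all averages of $F$ have bounded second moments; in the second case this is \eqref{apriori}. A given $z\in\Lambda$ and the origin lie in different cubes of side $2^{n+J}$ with probability at most $Cs2^{-J}$. Therefore
$$
\E\bigl|\av F_{n-J}(z)-\av F_n(0)\bigr|^2\le C\,\E\bigl|\av F_{n-J}-\av F_{n+J}\bigr|^2+Cs2^{-J}.
$$
Martingale increments are orthogonal, and each occurs for at most $2J$ values of $n$. So $\sum_{n\in I_m}\E\delta_n^2\le CJ$, and Cauchy-Schwarz gives
\begin{equation}\label{deltas}
\sum_{n\in I_m}\E\delta_n\le Cm^{3/4}.
\end{equation}

\emph{Step 2: a deterministic estimate.} Suppose that $\chi_n(0)=1$. Write $(\xi',\xi''):=\Xi_n(0)$, and let $a$ and $\bar g$ be the corresponding matrix and fundamental solution. We claim that
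\begin{equation}\label{homog}
\ell^2|g(0,z)-\bar g(z)|\le C(s^{-\gamma}+s^C\delta_n),\qquad\ell<|z|\le2\ell,
\end{equation}
where we may assume $\gamma\le1$. The proof is a two-scale expansion with locally normalized coordinates. Norms are those of $\ell^2(\Z^4)$, restricted to $[-2s\ell,2s\ell]^4$.

Put $\Psi_i:=\sum_k\Phi_k((\xi')^{-1})_{ki}$. Let $\psi_i(x):=\Psi_i(x)-x_i$, shifted by a constant to have mean zero on this cube. By the definition of $\delta_n$,
\begin{equation}\label{small}
\|\av{\nabla_j\psi_i}_{n-J}\|+\|\av{\omega_j\nabla_j\Psi_i}_{n-J}-a_{ji}\|+2^{-J/2}\bigl\|1+|\Xi|\bigr\|\le s^C\ell^2\delta_n,
\end{equation}
and the same holds with norms over $\Lambda$. Mollify $\psi_i$ smoothly at the scale $2^{-J/2}\ell$. This changes it by at most $C2^{-J/2}\ell\|\nabla\psi_i\|_{\ell^2(\Lambda)}$ in norm. The gradient of the mollified function has norm at most
$$
C\|\av{\nabla\psi_i}_{n-J}\|_{\ell^2(\Lambda)}+C2^{-J/2}\|\nabla\psi_i\|_{\ell^2(\Lambda)}.
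$$
The Poincar\'e inequality thus gives
\begin{equation}\label{psi}
\|\psi_i\|\le s^C\ell^3\delta_n.
\end{equation}

Let $f$ be the uniform probability on $B(0,\ell/s)$ and let $\mathsf u:=gf$. Then $0\le\mathsf u\le s^C\ell^{-2}$. The energy of $\mathsf u$ is $\sum f\mathsf u$, so $\|\nabla\mathsf u\|\le s^C\ell^{-1}$. Let $f'$ be a smooth probability density at the scale $\ell/s$, supported in $B(z,\ell/s)$. Let $\varphi$ be $\bar g*f'$ multiplied by a smooth cutoff that equals one on $B(0,s\ell/2)$ and vanishes off $B(0,s\ell)$. Its derivatives of order $k\le3$ are bounded by $s^C\ell^{-2-k}$.

Define $\tilde\varphi:=\varphi+\sum_i\psi_i\nabla_i\varphi$. The discrete product rule gives
$$
\nabla_j\tilde\varphi=\sum_i\nabla_j\Psi_i\,\nabla_i\varphi+\sum_i\psi_i(\cdot+e_j)\,\nabla_j\nabla_i\varphi.
$$
Test the equation for $\mathsf u$ against $\tilde\varphi$, and the harmonicity of $\Psi_i$ against $\mathsf u\nabla_i\varphi$. With $T_{ji}:=\mathsf u(\cdot+e_j)\nabla_j\nabla_i\varphi$, we obtain
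\begin{equation}\label{twoscale}
\sum_xf\tilde\varphi=-\sum_{x,i,j}(\omega_j\nabla_j\Psi_i)\,T_{ji}+\sum_{x,i,j}\omega_j\,\psi_i(\cdot+e_j)\,(\nabla_j\nabla_i\varphi)\,\nabla_j\mathsf u.
\end{equation}
By \eqref{psi}, both the last sum and $\sum f(\tilde\varphi-\varphi)$ are $O(s^C\ell^{-2}\delta_n)$. We have $\|T_{ji}\|\le s^C\ell^{-4}$ and $\|\nabla T_{ji}\|\le s^C\ell^{-5}$. The Poincar\'e inequality on the small cubes gives $\|T_{ji}-\av{T_{ji}}_{n-J}\|\le s^C2^{-J}\ell^{-4}$. So \eqref{small} allows us to replace $\omega_j\nabla_j\Psi_i$ by $a_{ji}$ in \eqref{twoscale}, with an error of the same order. Replacing differences by derivatives costs $O(s^C\ell^{-3})$, and $\ell^{-1}\le\delta_n$. Hence
$$
\sum_xf\varphi=-\sum_{x,i,j}\mathsf u\,a_{ji}\,\partial_j\partial_i\varphi+O(s^C\ell^{-2}\delta_n).
$$

The left-hand side equals $\bar g(z)+O(s^{-1}\ell^{-2})$. The function $-\sum a_{ji}\partial_j\partial_i\varphi$ is $f'$ plus a remainder of size $O((s\ell)^{-4})$. The remainder is supported where $|x|\asymp s\ell$, and there $\mathsf u\le C(s\ell)^{-2}$, so it contributes $O((s\ell)^{-2})$. Finally, Lemma~\ref{pot}(ii), applied to each variable of $g$, gives $\sum\mathsf uf'=g(0,z)+O(s^{-\gamma}\ell^{-2})$. This proves \eqref{homog}.

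\emph{Step 3: summation.} Still assuming $\chi_n(0)=1$, replace $g(0,z)$ by $\bar g(z)$ in $h_n(0)$, using \eqref{homog} and \eqref{apriori}. Next replace $u_m$ by $\av{u_m}_{n-J}$, which costs $O(2^{-J}m^{-2})$ by \eqref{apriori}. Then replace $\av{u_m}_{n-J}$ by $U_n(0)$, which costs $O(m^{-2}s^C\delta_n)$. The remaining Riemann sum equals $b_n(0)+O(\ell^{-1})$. Altogether, at the origin,
$$
\chi_n|h_n-b_nU_n|\le Cm^{-2}(s^{-\gamma}+s^C\delta_n).
$$
By \eqref{deltas}, the sum of the expectations over $n\in I_m$ is at most $C(m^{-1-\gamma\vartheta}+m^{-5/4+C\vartheta})$. The lemma follows by choosing $\vartheta$ small.
\end{proof}

\end{document}
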